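\documentclass[11pt]{amsart}
\usepackage{amssymb, enumerate, fullpage}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\tth}{^{\operatorname{th}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\hat{h}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Points of Small Height]{Logarithmic Bounds for Rational Points of Small Height Under Quadratic Dynamical Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x^2+c$ be a quadratic polynomial over a number field $K$ with at most $s$ bad places. We show that it has $O(\log s)$ preperiodic points in $K$, and that every other point of $K$ has canonical height at least $h(c)/s^{C}$, provided that $h(c)\geq Cs\log s$. The constants are absolute and effective. The bounds known previously, which need no such proviso, are $O(s\log s)$ for the first quantity and exponentially small in $s$ for the second. Over $\QQ$ the proviso excludes only parameters whose height is within a constant factor of the least that $s$ bad places allow. As a consequence we obtain an effective bound for the length of a chain of rational iterated pre-images of an arbitrary point, logarithmic in $s$ and in the height of the point. The proof lifts a point of small height from $K$ to a function field.
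\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, let $c\in K$, and put $f_c(x)=x^2+c$. Write $h$ for the absolute logarithmic Weil height and $f_c^N$ for the $N\tth$ iterate. The \textbf{canonical height} of $\xi\in K$ is
\[
\hh_c(\xi)=\lim_{N\to\infty}2^{-N}h\bigl(f_c^N(\xi)\bigr).
\]
It vanishes exactly at the preperiodic points, and an $N\tth$ pre-image of $a$ has canonical height $2^{-N}\hh_c(a)$. So questions about rational preperiodic points and about rational iterated pre-images are both questions about points of small canonical height. Morton and Silverman \cite{MS} conjectured that the number of preperiodic points in $K$ is bounded in terms of $[K:\QQ]$. Silverman's conjecture \cite[\S4.11]{Silverman} predicts that $\hh_c(\xi)\gg_K h(c)$ at all other points.

When the target $a$ is fixed and $c$ varies, the pre-images are now well understood. Their number is bounded by \cite{FHIJMTZ}, a result that Ji and Xie \cite{JX} have extended to all non-isotrivial one-parameter families of rational maps. For $a=0$ and $K=\QQ$, Faber, Hutz and Stoll \cite{FHS} found the exact bound conditionally, and Sano \cite{Sano} removed their hypotheses. The general bounds come from Faltings' theorems and give no control on the dependence on $a$; see \cite{Faber} for a conditional statement.

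The two conjectures remain open for $f_c$. Zhang \cite{Zhang} recently proved uniform boundedness over each number field for $x^d+c$ with $d\geq4$, but for $d=2$ there are only conditional proofs, such as Looper's \cite{LooperABC}. The unconditional results involve the bad places. We normalize $|\cdot|_v$ to extend a standard absolute value of $\QQ$, and we call a place $v$ of $K$, archimedean or not, \textbf{bad} if $|c|_v>1$. Improving an exponential bound of Call and Goldstine \cite{CG}, Benedetto proved the following.

\begin{thm}[\cite{Benedetto}]\label{Thm: Benedetto}
If $c$ has at most $s\geq2$ bad places, then $f_c$ has $O(s\log s)$ preperiodic points in $K$, with an implied constant depending only on $[K:\QQ]$.
\end{thm}

Yap \cite{Yap} obtained the same order of magnitude for rational maps. Ingram \cite{Ingram} proved $\hh_c(\xi)\gg h(c)$ with a constant depending on $s$ and $[K:\QQ]$, and Looper \cite{LooperHeight} did so for general polynomials. In all such estimates known to us, the constant decays at least exponentially in $s$. Our main result improves both bounds exponentially, under a hypothesis on $h(c)$.

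\begin{thm}\label{Thm: Main}
There is an effectively computable absolute constant $C$ with the following property. Let $K$ be a number field, and let $c\in K$ have at most $s\geq2$ bad places. Suppose that
\begin{equation}\label{Eq: Hypothesis}
h(c)\geq Cs\log s .
\end{equation}
\begin{enumerate}[\textup(a\textup)]
\item The map $f_c$ has at most $8\log_2s+136$ preperiodic points in $K$, and every cycle in $K$ has length at most $\log_2s+18$.
\item Every $\xi\in K$ that is not preperiodic satisfies $\hh_c(\xi)\geq h(c)/s^{C}$.
\end{enumerate}
\end{thm}

Nothing here depends on $K$, or even on its degree. For a statement with this uniformity, the logarithm in (a) and the power of $s$ in (b) are of the correct shape (Remark~\ref{Rem: Sharp}).

The theorem does not prove either conjecture, and we have not been able to remove \eqref{Eq: Hypothesis}. A rational number with exactly $s$ bad places has height at least $\log s!\geq\frac12s\log s$. So over $\QQ$, the hypothesis asks that $h(c)$ exceed the trivial lower bound by a constant factor. For given $s$ and $[K:\QQ]$ it excludes finitely many $c$. In fact, we only need a fixed proportion of the height to come from places where $c$ is large. Put $r_v=[K_v:\QQ_v]/[K:\QQ]$.

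\begin{thm}\label{Thm: General}
Let $0<\varphi\leq1$ and $A=\lceil4032/\varphi\rceil$. There is an effectively computable constant $C(\varphi)$ with the following property. Let $c\in K$ satisfy $h(c)\geq C(\varphi)$, and let $\Sigma$ be a set of at most $s\geq2$ places of $K$ such that
\[
|c|_v\geq s^{C(\varphi)}\quad\text{for all }v\in\Sigma,\qquad \sum_{v\in\Sigma}r_v\log|c|_v\geq\varphi\,h(c).
\]
Then at most $8\log_2(16As)$ points $\xi\in K$ satisfy $\hh_c(\xi)\leq h(c)/s^{C(\varphi)}$. All of them are preperiodic, with eventual period at most $1+\log_2(16As)$.
\end{thm}

For pre-images we get an effective bound in which the target is arbitrary. Levin \cite{Levin} gave earlier effective bounds for parameters with a bounded number of bad places.

\begin{cor}\label{Cor: Preimages}
Under the hypotheses of Theorem~\ref{Thm: Main}, let $a\in K$. If $a$ is preperiodic, then it has at most $8\log_2s+136$ iterated pre-images in $K$. If $a$ is not preperiodic and has an $N\tth$ pre-image in $K$, then
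\[
N\leq C\log_2s+\log_2\bigl(2+h(a)/h(c)\bigr).
\]
\end{cor}

We record two more consequences. The first concerns families in which \eqref{Eq: Hypothesis} is automatic. The second is a bound of Lehmer type, polynomial in the degree, over a long range of degrees.

\begin{cor}\label{Cor: Others}
There is an effectively computable absolute constant $C'$ such that the following hold.
\begin{enumerate}[\textup(a\textup)]
\item If $m\geq C'$, then the conclusions of Theorem~\ref{Thm: Main} hold over $\QQ$ for every $c=b^m$ with $b\in\QQ\smallsetminus\{0,\pm1\}$.
\item If $c\in\ZZ$ and $2\leq d\leq|c|^{1/C'}$, then every algebraic number $\xi$ of degree at most $d$ is either preperiodic for $f_c$ or satisfies $\hh_c(\xi)\geq d^{-C'}\log|c|$.
\end{enumerate}
\end{cor}

The proof runs as follows. At a place where $c$ is large, a point $\xi$ of small height is very close to the value of a universal Laurent series in $1/\sqrt{-c}$, which is selected by a sequence of signs. We construct a polynomial in $\sqrt{-c},\xi,f_c(\xi),f_c^2(\xi),\ldots$ that vanishes to moderate order along these series. Treating the iterates as separate variables keeps its degree and its logarithmic height down to $O(\log s)$. By the product formula it vanishes at $\xi$. This in turn forces it to vanish to much higher order along the series, since its first nonzero coefficient is a rational number of small height that would have to be $v$-adically tiny. A minimal polynomial of this kind has an irreducible factor whose roots have very small canonical height over the function field. We show that such roots are preperiodic. Thus all the small points are specializations of preperiodic points in a single function field of degree $O(s)$, where Galois theory counts them.

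In \S\ref{Sec: Analogy} we compare the problem with its counterpart for elliptic and modular curves. The Laurent series and the other geometric tools are set up in \S\ref{Sec: Geometry}, and \S\ref{Sec: Function field} gives the height bound over the function field. The auxiliary polynomials are constructed in \S\ref{Sec: Forms} and used in \S\ref{Sec: Lifting} to lift a small point. We deduce the results above in \S\ref{Sec: Proofs}.

\section{The modular curve analogy}\label{Sec: Analogy}

A point of canonical height $\eta\,h(E)$ on an elliptic curve $E$ has about $\eta^{-1/2}$ multiples of height at most $h(E)$. Hence a polynomial bound for the number of small points gives a polynomial lower bound for $\eta$. A point of canonical height $\eta\,h(c)$ for $f_c$ has only about $\log_2(1/\eta)$ small iterates. This is why counting bounds of the size in Theorem~\ref{Thm: Benedetto} lead to exponentially small height bounds, and why the two parts of Theorem~\ref{Thm: Main} belong together.

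The reason to expect a logarithm is Runge's method. In Bombieri's formulation \cite{Bombieri}, it bounds the height of a rational point of an affine curve when the point is non-integral at fewer places than there are rational points at infinity. Bilu and Parent \cite{BP} made this explicit on modular curves by means of modular units. Dynamical curves have far more points at infinity: when the curve $f_c^N(x)=a$ is nonsingular, it has $2^{N-1}$ of them, all rational \cite[\S4]{FHS}. Levin \cite{Levin} applied Runge's method to such curves. However, the resulting bound depends on the curve, and a point of small canonical height does not come to us on any fixed curve. Our main task is to construct a curve from the point.

\section{The geometry at infinity}\label{Sec: Geometry}

Let $u$ be an indeterminate, and put $t=1/u$ and $f(x)=x^2-u^2$. Let $\Omega$ be an algebraic closure of $\QQ(\!(t)\!)$, with its valuation normalized by $\ord t=1$. We write $\|\beta\|=-\ord\beta$ for the order of pole.

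For a sequence of signs $\eps=(\eps_0,\eps_1,\ldots)$, let $\eps'=(\eps_1,\eps_2,\ldots)$. The equations
\[
y_\eps=\eps_0\sqrt{1+t\,y_{\eps'}},
\]
with the binomial series for the square root, determine power series $y_\eps\in\QQ[\![t]\!]$ with constant term $\eps_0$. We call $z_\eps=u\,y_\eps$ an \textbf{arc}. It satisfies $f(z_\eps)=z_{\eps'}$. This is the usual coding of a non-archimedean Julia set by itineraries; compare \cite{BBP}. Let $\mu$ be the probability measure on arcs for which the signs are independent and uniform. The \textbf{length} of a polynomial with integer coefficients is the sum of their absolute values.

\begin{lem}\label{Lem: Coefficients}
Consider a polynomial in $t$ and finitely many $y_\eps$, with integer coefficients, of length at most $\Lambda$ and of total degree at most $e$ in the $y_\eps$. Its expansion $\sum a_mt^m$ satisfies $4^ma_m\in\ZZ$ and $|a_m|\leq\Lambda2^e4^m$.
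\end{lem}

\begin{proof}
Since $\sqrt{1+4X}\in\ZZ[\![X]\!]$, we have $y_\eps(4t)\in\ZZ[\![t]\!]$. The maps $y\mapsto\pm\sqrt{1+ty}$ preserve the set of holomorphic functions on $|t|<1/4$ bounded by $2$. So $y_\eps$ agrees to any given order with such a function, and Cauchy's estimate applies.
\end{proof}

For $\beta\in\Omega$ define
\[
G(\beta)=\lim_{i\to\infty}2^{-i}\max\{1,\|f^i(\beta)\|\}.
\]
The sequence is non-increasing. We have $G(f(\beta))=2G(\beta)$. Moreover $G(\beta)=\|\beta\|$ if $\|\beta\|>1$, and $0\leq G(\beta)\leq1$ otherwise.

\begin{lem}\label{Lem: Arcs}
Let $\beta\in\Omega$, and let $N\geq0$ be an integer.
\begin{enumerate}[\textup(a\textup)]
\item If the sign sequences of two arcs $z,z'$ first differ at index $N$, then $\ord(z-z')=N-1$.
\item If $z$ is an arc and $\ord(\beta-z)\geq N-1$, then $\ord(f^i(\beta)-f^i(z))\geq N-1-i$ for $0\leq i\leq N$. In particular $G(\beta)\leq2^{-N}$.
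\item If $\|f^i(\beta)\|\leq1$ for $0\leq i\leq N$, then $\ord(\beta-z)\geq N-1$ for some arc $z$. Every preperiodic point of $f$ in $\Omega$ is an arc.
\item $\int\|z-\beta\|\,d\mu(z)=G(\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) follow from $f(\beta)-f(z)=(\beta-z)(\beta+z)$. In (c), for $i<N$ the element $(tf^i(\beta))^2=1+t^2f^{i+1}(\beta)$ has residue $1$. So $tf^i(\beta)$ has residue $\eps_i=\pm1$. If $z$ is an arc beginning with these signs, then $\|f^i(\beta)+f^i(z)\|=1$ for $i<N$. We conclude by descending induction from $\|f^N(\beta)-f^N(z)\|\leq1$. For a preperiodic point, one arc works for all $N$.

Let $U(\beta)$ be the integral in (d). The two pre-images of an arc are arcs with opposite first signs, so $U(f(\beta))=2U(\beta)$. If $\|\beta\|>1$ then $U(\beta)=\|\beta\|$. If $\|\beta\|\leq1$ then $-1\leq U(\beta)\leq1$, because by (a) the arcs with $\ord(z-\beta)\geq m$ have measure at most $2^{-m-1}$ for each integer $m\geq0$. Thus $U-\max\{1,\|\cdot\|\}$ is bounded, and $U=G$.
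\end{proof}

If $m=\sum m_i2^i$ is the binary expansion of $m\geq0$, set
\[
X_m(x)=\prod_if^i(x)^{m_i},\qquad e(m)=\sum_im_i .
\]
This is a monic polynomial in $x$ of degree $m$; such bases are also used in \cite{Baker,Benedetto}. Since $\|f^i(\beta)\|\leq1+2^iG(\beta)$, we have
\begin{equation}\label{Eq: Xm}
\|X_m(\beta)\|\leq e(m)+m\,G(\beta).
\end{equation}

Let $L$ be a finite extension of $\QQ(u)$. A \textbf{branch} of $L$ is a $\QQ(u)$-embedding $\sigma\colon L\to\Omega$. A place of $L/\QQ$ is \textbf{finite} if it is not a pole of $u$. For $\alpha\in L$, let $p_L(\alpha)$ be the degree over $\QQ$ of the finite part of its polar divisor. The product formula gives
\begin{equation}\label{Eq: Product formula}
p_L(\alpha)+\sum_\sigma\|\sigma\alpha\|\geq0\qquad(\alpha\neq0),
\end{equation}
the left side being the degree of the finite part of the divisor of zeros. Put
\[
H_L(\alpha)=p_L(\alpha)+\sum_\sigma G(\sigma\alpha),\qquad \hh_f(\alpha)=\frac{H_L(\alpha)}{[L:\QQ(u)]}.
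\]
Then $\hh_f$ is the canonical height of $f$. It is independent of $L$, and $\hh_f(f(\alpha))=2\hh_f(\alpha)$. The next lemma is a form of the dynamical Mahler formula \cite{PST}.

\begin{lem}\label{Lem: Mahler}
Let $k$ be a finite extension of $\QQ(u)$, and let $F\in k[x]$ be nonzero, with coefficients integral over $\QQ[u]$. Choose one root $\alpha_j$ of each irreducible factor of $F$. Then
\[
0\leq\sum_jH_{k(\alpha_j)}(\alpha_j)\leq\sum_\sigma\int\|F^\sigma(z)\|\,d\mu(z),
\]
where $\sigma$ runs over the branches of $k$.
\end{lem}

\begin{proof}
Let $\lambda$ be the leading coefficient. Gauss's lemma at the finite places shows that $\sum_jp_{k(\alpha_j)}(\alpha_j)$ is at most the degree of the finite zeros of $\lambda$, which is $\sum_\sigma\|\sigma\lambda\|$. By Lemma~\ref{Lem: Arcs}(d), each integral equals $\|\sigma\lambda\|$ plus the sum of $G$ over the roots of $F^\sigma$.
\end{proof}

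Finally we need the Galois theory of the generic preperiodic points. The following statement is the irreducibility of the dynamical modular curves $X_1(G)$ in characteristic zero, proved by Doyle on the basis of work of Bousch \cite{Bousch} and Morton \cite{Morton}.

\begin{thm}[\cite{Doyle}]\label{Thm: Doyle}
Let $\mathcal P$ be the set of preperiodic points of $f$ in an algebraic closure of $\QQ(u^2)$, and let $X\subset\mathcal P$ be finite with $f(X)\subset X$. Every injection $X\to\mathcal P$ that commutes with $f$ is induced by an element of the absolute Galois group of $\QQ(u^2)$.
\end{thm}

\begin{cor}\label{Cor: Count}
An extension of $\QQ(u)$ of degree $D$ contains at most $8\log_2(2D)$ preperiodic points of $f$. Their eventual periods are at most $1+\log_2(2D)$.
\end{cor}

\begin{proof}
Let $X$ be a finite set of preperiodic points in the field, stable under $f$ and under $x\mapsto-x$. By Theorem~\ref{Thm: Doyle}, at most $2D$ injections $X\to\mathcal P$ commute with $f$. Since $0$ is not preperiodic, $\#X=2m$ with $m=\#f(X)$.

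Let $R_q$ be the number of $q$-cycles in $\mathcal P$. Counting sign sequences gives $qR_q\geq\max\{2^{q-1},2^{q/2}\}$, which proves the bound on periods. A union of $r$ cycles of length $q$ has
\[
q^rR_q(R_q-1)\cdots(R_q-r+1)\geq(qR_q)^{r/2}\geq2^{qr/4}
\]
injections of the required kind. So if $X$ contains $m'$ periodic points, they admit at least $2^{m'/4}$ injections. We extend these backwards along $X$. There are two choices for the pair of pre-images of each of the $m-m'$ non-periodic points of $f(X)$. Hence $2D\geq2^{m/4}$.
\end{proof}

\section{Points of Small Height over $\QQ(u)$}\label{Sec: Function field}

At $u=0$ the map $f$ becomes squaring, which acts on roots of unity of odd order as a Galois automorphism. This gives a congruence that can play the part of the Frobenius congruence in Dobrowolski's method \cite{Dobrowolski}. We also use a weak form of his theorem: a nonzero algebraic number of degree at most $E$ that is not a root of unity has height $\gg E^{-2}$, with an effective absolute constant.

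\begin{prop}\label{Prop: Lehmer}
There is an effectively computable integer $C_1\geq1$ such that every $\alpha$ of degree $E$ over $\QQ(u)$ with $\hh_f(\alpha)<(2E)^{-C_1}$ is preperiodic for $f$.
\end{prop}

\begin{proof}
Put $\ell=\lceil\log_22E\rceil$ and $N=C_0\ell$, where $C_0\geq24$ is a large absolute integer, and take $C_1=2C_0+1$. Let $L=\QQ(u,\alpha)$ and $\alpha_j=f^j(\alpha)$. Then $H_L(\alpha)<2^{-N}$. So $\alpha$ is integral over $\QQ[u]$, and
\begin{equation}\label{Eq: Deep}
\|\sigma\alpha_j\|\leq1\quad\text{for all branches $\sigma$ and all $j\leq N$.}
\end{equation}
Let $\Phi_j\in\QQ[u][x]$ be the characteristic polynomial of $\alpha_j$ for $L/\QQ(u)$. Let $\omega_1,\ldots,\omega_E$ be the roots of $\Phi_0$ at $u=0$. The roots of $\Phi_j$ at $u=0$ form the multiset $Z_j=\{\omega_i^{2^j}\}$.

We first show that each $\omega_i$ is zero or a root of unity. Take $j=N-2\ell$ and $1\leq m\leq E$. The trace of $X_m(\alpha_j)$ is a polynomial in $u$ whose constant term is the $m\tth$ power sum $P_m$ of $Z_j$. The polynomial $X_m$ is a product of at most $\ell$ iterates $f^i$ with $i<\ell$. By \eqref{Eq: Deep} and Lemma~\ref{Lem: Arcs}(b,c), each $X_m(\sigma\alpha_j)$ is therefore congruent modulo $t$ to the value of $X_m$ at an arc. Lemma~\ref{Lem: Coefficients} and $e(m)\leq m$ give
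\[
4^mP_m\in\ZZ,\qquad|P_m|\leq(8E)^m .
\]
By Newton's identities, the $m\tth$ elementary symmetric function of $Z_j$ lies in $(m!\,4^m)^{-1}\ZZ$ and has absolute value at most $(8E)^m$. So the elements of $Z_j$ have height $O(E^2)$, and
\[
h(\omega_i)\ll E^22^{-j}\leq E^2(2E)^{2-C_0}.
\]
For large $C_0$, the claim follows from Dobrowolski's theorem.

The $2$-part of the order of a root of unity of degree at most $E$ is at most $2E\leq2^\ell$. So for $j\geq\ell$, the Galois-stable multiset $Z_j$ consists of zeros and of roots of unity of odd order. It follows that $Z_j=Z_\ell$ for all $j\geq\ell$.

Not all the $\omega_i$ vanish. Otherwise $\nu(\alpha)\geq1/E$ for each valuation $\nu$ of $L$ above $u=0$, normalized by $\nu(u)=1$. Since $\nu(\alpha_{j+1})\geq\min\{2\nu(\alpha_j),2\}$, we would get $\nu(\alpha_\ell)\geq2$. Then $\alpha_\ell/u^2$ would have no finite pole and would vanish on all branches. This forces $\alpha_\ell=0$ and $\alpha_{\ell+1}=-u^2$, contrary to \eqref{Eq: Deep}.

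Hence $Z_j\neq-Z_j$ for $j\geq\ell$. So $-\alpha_j$ is not conjugate to $\alpha_j$, and $\QQ(u,\alpha_j)=\QQ(u,\alpha_{j+1})$. The minimal polynomials $\Psi_j$ of the $\alpha_j$ with $j\geq\ell$ therefore have a common degree $E'$, and they are all congruent modulo $u$. In particular $u^{E'}$ divides the resultant of any two of them.

Put $r=16\ell$, and suppose that $\Psi_\ell,\ldots,\Psi_{\ell+r-1}$ are distinct. The discriminant of their product is then a nonzero polynomial in $u$ divisible by $u^{r(r-1)E'}$. It equals $\det(X_m(\beta))^2$, where $0\leq m<rE'$ and $\beta$ runs over the roots of the product in $\Omega$. As $rE'\leq2^{5\ell}$, each entry has pole order at most $5\ell$, by \eqref{Eq: Deep}. So the discriminant has degree at most $10\ell rE'$, which is less than $r(r-1)E'$. This contradiction shows that $\Psi_i=\Psi_j$ for some $i<j$. Then $f^{j-i}$ maps the finite set of roots of $\Psi_i$ to itself, and $\alpha$ is preperiodic.
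\end{proof}

\section{The Arithmetic of Auxiliary Polynomials}\label{Sec: Forms}

Fix $0<\varphi\leq1$ and an integer $s\geq2$. Put $\varphi_0=\varphi/112$ and $A=\lceil36/\varphi_0\rceil$, and define
\begin{gather*}
J=\lceil\log_2(16A^2s)\rceil,\qquad n=(C_1+7)J,\\
T_1=AJ,\qquad T_2=(400A^2+2C_1+24)J,\qquad T_3=128AT_2,\qquad N_0=n+7J+T_3 .
\end{gather*}
All six of these integers are $O_\varphi(\log s)$.

In this section and the next, we assume that $c=-\theta^2$ with $\theta\in K$, and we put $\tau=1/\theta$. For a set $S$ of bad places, its \textbf{weight} is
\[
w(S)=h(\theta)^{-1}\sum_{v\in S}r_v\log|\theta|_v.
\]
We assume given a set $\Sigma$ of at most $s$ places such that
\begin{equation}\label{Eq: Standing}
|\theta|_v>2^{7T_3}\quad(v\in\Sigma),\qquad w(\Sigma)\geq\varphi,\qquad h(\theta)>16/\varphi_0 .
\end{equation}
A point $\xi\in K$ is \textbf{small} if $\hh_c(\xi)\leq\varphi\,2^{-N_0-1}h(\theta)$. We write $\xi_i=f_c^i(\xi)$.

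By Lemma~\ref{Lem: Coefficients}, every polynomial in $u$ and the arcs converges at $t=\tau$ in $K_v$, for each $v\in\Sigma$. We denote this evaluation homomorphism by $\operatorname{ev}_v$.

\begin{lem}\label{Lem: Itinerary}
Let $v\in\Sigma$, and suppose that $|\xi_i|_v\leq2|\theta|_v$ for $0\leq i\leq N$. For each $i<N$ there is a unique sign $\eps_i$ with $|\tau\xi_i-\eps_i|_v\leq8|\tau|_v$. If $z$ is an arc beginning with these signs, then
\[
\bigl|\tau\xi_i-\tau\operatorname{ev}_v(f^i(z))\bigr|_v\leq4(4|\tau|_v)^{N-i}\qquad(0\leq i\leq N).
\]
In particular, if the hypothesis holds for all $N$, then $\xi=\operatorname{ev}_v(z_\eps)$.
\end{lem}

\begin{proof}
The numbers $\eta_i=\tau\xi_i$ satisfy $\eta_i^2=1+\tau\eta_{i+1}$. Since $|2|_v\geq1/2$, one of $|\eta_i\pm1|_v$ is at least $1/4$, and then the other is at most $8|\tau|_v$. The numbers $\eta_i'=\tau\operatorname{ev}_v(f^i(z))$ satisfy the same recursion. By Lemma~\ref{Lem: Coefficients}, $\eta_i'$ is within $16|\tau|_v$ of the $i\tth$ sign of $z$. So for $i<N$ we have $|\eta_i+\eta_i'|_v\geq1/4$, whence $|\eta_i-\eta_i'|_v\leq4|\tau|_v|\eta_{i+1}-\eta_{i+1}'|_v$.
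\end{proof}

Let $W$ be a finite set of preperiodic points of $f$, algebraic over $\QQ(u)$, with $f(W)\subset W$. Put
\[
R=\QQ[u][W],\qquad k=\QQ(u,W),\qquad D=[k:\QQ(u)].
\]
The ring $R$ is integral over $\QQ[u]$, and every branch of $k$ sends the elements of $W$ to arcs.

\begin{lem}\label{Lem: Branch}
Let $\pi\colon R\to K$ be a homomorphism with $\pi(u)=\theta$. For each $v\in\Sigma$ there is a branch $\sigma_v$ of $k$ with $\pi=\operatorname{ev}_v\circ\,\sigma_v$.
\end{lem}

\begin{proof}
Suppose not. As $R$ is not a finite union of proper $\QQ$-subspaces, some $r\in R$ has $\pi(r)\neq\operatorname{ev}_v(\sigma r)$ for all $\sigma$. But $r$ is a root of $\prod_\sigma(X-\sigma r)\in\QQ[u][X]$. Setting $u=\theta$ gives a contradiction.
\end{proof}

A \textbf{lift} is a triple $(W,\pi,(\sigma_v)_{v\in\Sigma})$ as in Lemma~\ref{Lem: Branch} for which
\begin{equation}\label{Eq: Lift}
D\leq4As\qquad\text{and}\qquad\#\{\sigma_v:v\in\Sigma\}\geq D/(8A).
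\end{equation}
There is a lift with $W$ empty. For the rest of this section, fix a lift and a small point $\xi$.

Recall that $\hh_c=\sum_vr_vg_v$, where $g_v(x)=\lim2^{-i}\log^+|f_c^i(x)|_v$. If $|x|_v>2\max\{1,|\theta|_v\}$, then $|f_c(x)|_v\geq\frac34|x|_v^2$, and so $g_v(x)\geq\log(\frac34|x|_v)$. At a finite place, $g_v(x)=\log|x|_v$ as soon as $|x|_v>\max\{1,|\theta|_v\}$. Therefore
\begin{equation}\label{Eq: Local height}
\log^+|x|_v\leq\log^+|\theta|_v+g_v(x)+\log^+|2|_v
\end{equation}
at every place. Let $\Sigma_\xi$ be the set of $v\in\Sigma$ with $|\xi_i|_v\leq2|\theta|_v$ for all $i\leq N_0$. At the other places of $\Sigma$ we have $g_v(\xi)\geq2^{-N_0}\log|\theta|_v$. Since $\xi$ is small,
\[
w(\Sigma_\xi)\geq\varphi/2 .
\]
For each $v\in\Sigma_\xi$, choose an arc $z_v$ as in Lemma~\ref{Lem: Itinerary} with $N=N_0$. We call a subset $S\subset\Sigma_\xi$ \textbf{heavy} if $w(S)\geq\varphi_0$.

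By a \textbf{form} we mean a polynomial $P$ with integer coefficients, of total degree at most $3J$ and length at most $2^{5T_1}$, in variables $U$, $(Y_a)_{a\in W}$ and $(Z_i)_{0\leq i<n+J}$. We attach to it a number and, for $v\in\Sigma_\xi$, a Laurent series:
\[
P_\xi=P\bigl(\theta,(\pi a),(\xi_i)\bigr)\in K,\qquad P_v=P\bigl(u,(\sigma_va),(f^i(z_v))\bigr)\in\QQ(\!(t)\!).
\]
If no $Z_i$ occurs in $P$, then $P_v$ is defined for every $v\in\Sigma$.

\begin{prop}\label{Prop: Transfer}
Let $P$ be a form such that $\ord P_v\geq T_1$ for all $v$ in a heavy set $S$. Then $P_\xi=0$, and $\ord P_v\geq T_3$ for every $v$ at which $P_v$ is defined.
\end{prop}

\begin{proof}
Fix $v$, write $t^{3J}P_v=\sum_{m\geq0}a_mt^m$, and put $\Lambda=2^{6T_1}$. By Lemma~\ref{Lem: Coefficients}, $4^ma_m$ is an integer of absolute value at most $\Lambda16^m$. Hence
\begin{equation}\label{Eq: Liouville}
|a_m|_v\leq\Lambda4^m,\qquad\text{and}\qquad|a_m|_v\geq\Lambda^{-1}16^{-m}\ \text{ if }a_m\neq0 .
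\end{equation}
The number $\tau^{3J}P_\xi$ is a polynomial in $\tau$, the $\tau\pi(a)$ and the $\tau\xi_i$, all of absolute value at most $2$. By Lemma~\ref{Lem: Itinerary}, replacing each $\xi_i$ by $\operatorname{ev}_v(f^i(z_v))$ changes it by at most
\[
6J\Lambda(4|\tau|_v)^{6J+T_3}\leq\Lambda(4|\tau|_v)^{3J+T_3}.
\]
Estimating the tail of the series by \eqref{Eq: Liouville}, we get
\begin{equation}\label{Eq: Approximation}
\Bigl|\tau^{3J}P_\xi-\sum_{m<q}a_m\tau^m\Bigr|_v\leq3\Lambda(4|\tau|_v)^q\qquad(0\leq q\leq3J+T_3).
\end{equation}

For $v\in S$, take $q=3J+T_1$. The sum is zero, so $|P_\xi|_v\leq2^{11T_1}|\tau|_v^{T_1}\leq|\theta|_v^{-T_1/2}$. If $P_\xi\neq0$, this gives
\[
h(P_\xi)=h(1/P_\xi)\geq\tfrac12\varphi_0T_1h(\theta).
\]
On the other hand, the points $\pi(a)$ are preperiodic. So by \eqref{Eq: Local height}, the tuple $(1,\theta,(\pi a),(\xi_i))$ has projective height at most $h(\theta)+2^{n+J}\hh_c(\xi)+\log2\leq3h(\theta)$. Thus
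\[
h(P_\xi)\leq5T_1\log2+9Jh(\theta)\leq4T_1+\tfrac14\varphi_0T_1h(\theta).
\]
The two bounds are incompatible with \eqref{Eq: Standing}. Hence $P_\xi=0$.

Now let $v$ be arbitrary, and suppose that the first nonzero coefficient $a_m$ has $m<3J+T_3$. From \eqref{Eq: Liouville}, and \eqref{Eq: Approximation} with $q=m+1$, we obtain
\[
|\theta|_v\leq12\Lambda^264^m\leq2^{7T_3}.
\]
This again contradicts \eqref{Eq: Standing}.
\end{proof}

We next describe the spaces in which we look for forms. Fix a graded monomial order on the monomials in the elements of $W$. Keep those monomials that are not $\QQ(u)$-linear combinations of smaller ones in $k$. They form a basis $b_1,\ldots,b_D$ of $k/\QQ(u)$ that is closed under taking divisors. They are squarefree, because $a^2=f(a)+u^2$ for $a\in W$. So each has degree at most $\log_2D\leq J$. For $1\leq M\leq2^J$, let $V(M)\subset R[x]$ be the $\QQ$-vector space with basis
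\[
u^j\,b_l\,X_m(x)\qquad(0\leq j<J,\quad1\leq l\leq D,\quad0\leq m<M).
\]
Its dimension is $JDM$. By \eqref{Eq: Xm}, every $F\in V(M)$ satisfies
\begin{equation}\label{Eq: Growth}
\|F^\sigma(\beta)\|\leq3J+M\,G(\beta)
\end{equation}
for all branches $\sigma$ of $k$ and all $\beta\in\Omega$.

\begin{lem}\label{Lem: Disc}
Let $N\geq0$ be the least integer with $2^N\geq M/J$. Let $F\in V(M)$, let $\sigma$ be a branch of $k$, and let $z$ be an arc. Then the polynomial $F^\sigma(z+t^{N-1}y)$ in $y$ has coefficients in $t^{-4J}\QQ[\![t]\!]$. Consequently, if $\ord(\beta-z)\geq q\geq J$, then
\[
\ord\bigl(F^\sigma(\beta)-F^\sigma(z)\bigr)\geq q-5J .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{Lem: Arcs}(b) and \eqref{Eq: Growth}, the polynomial has pole order at most $3J+M2^{-N}\leq4J$ at every $y\in\Omega$ with $\ord y\geq0$. The same bound then holds for its coefficients. The last claim follows because $N\leq J$.
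\end{proof}

For $S\subset\Sigma_\xi$ and $0\leq i\leq n$, let $\rho_i(M,S)$ be the rank of the $\QQ$-linear map
\[
V(M)\longrightarrow\prod_{v\in S}t^{-3J}\QQ[\![t]\!]/t^{T_1}\QQ[\![t]\!],\qquad F\longmapsto\bigl(F^{\sigma_v}(f^i(z_v))\bigr)_{v\in S}.
\]
It is subadditive in $S$, and each factor on the right has dimension at most $2T_1$.

\begin{cor}\label{Cor: Auxiliary}
Suppose that $\rho_i(M,S)\leq JDM/2$ for some heavy set $S$. Then there is a nonzero $F\in V(M)$ with
\[
\ord F^{\sigma_v}(f^i(z_v))\geq T_3\qquad\text{for all }v\in\Sigma_\xi .
\]
If $M=1$, so that $F\in R$, then $\ord\sigma_vF\geq T_3$ for all $v\in\Sigma$.
\end{cor}

\begin{proof}
There are $JDM\leq2^{3J}$ unknown coefficients. By Lemma~\ref{Lem: Coefficients}, the kernel is defined by at most half as many linear equations, with integer coefficients of size at most $2^{3J}16^{3J+T_1}$. Siegel's lemma \cite[Lemma~2.9.1]{BG} gives a nonzero $F$ in the kernel whose coordinates are integers of size at most $2^{18J+4T_1}$. In the basis monomials, replace $u$ by $U$, each $a\in W$ by $Y_a$, and each $f^j(x)$ by $Z_{i+j}$. This turns $F$ into a polynomial of degree at most $3J$ and length at most $2^{21J+4T_1}\leq2^{5T_1}$. Apply Proposition~\ref{Prop: Transfer} to this form.
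\end{proof}

\section{Lifting a Point of Small Height}\label{Sec: Lifting}

\begin{thm}\label{Thm: Lifting}
Let $(W,\pi,(\sigma_v))$ be a lift, and let $\xi\in K$ be small. Then there is a lift $(W',\pi',(\sigma_v'))$ such that $W\subset W'$, the map $\pi'$ extends $\pi$, and $\xi\in\pi'(W')$.
\end{thm}

We keep the notation of \S\ref{Sec: Forms} and prepare the proof with three lemmas. Let $M\geq1$ be the least integer such that $\rho_0(M,S)\leq JDM/2$ for some heavy set $S$. The set $\Sigma_\xi$ is heavy and has rank at most $2T_1s$. So $M$ exists, and
\begin{equation}\label{Eq: Size of M}
D(M-1)<4As .
\end{equation}
Let $F\in V(M)$ be given by Corollary~\ref{Cor: Auxiliary} with $i=0$.

If $M=1$, then $F$ is a nonzero element of $R$, and \eqref{Eq: Lift} gives $\sum_\sigma\|\sigma F\|\leq3JD-T_3D/(8A)<0$. This contradicts \eqref{Eq: Product formula}. So $M\geq2$, and the minimality of $M$ yields
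\begin{equation}\label{Eq: Minimality}
\rho_0(M,S)\geq\rho_0(M-1,S)>JDM/4\qquad\text{for every heavy set }S .
\end{equation}

The first lemma shows that the high order of $F$ along the arcs is mostly caused by roots very close to them.

\begin{lem}\label{Lem: Roots}
Let $S_0$ be the set of $v\in\Sigma_\xi$ such that no root $\beta$ of $F^{\sigma_v}$ satisfies $\ord(\beta-z_v)\geq T_2$. Then $S_0$ is not heavy.
\end{lem}

\begin{proof}
By \eqref{Eq: Minimality}, it suffices to show that $\rho_0(M,S_0)\leq JDM/4$. Take $N$ as in Lemma~\ref{Lem: Disc}, and note that $2^N\min\{M,J\}\leq2M$.

A \emph{cell} $\kappa$ is a pair consisting of a branch $\sigma$ of $k$ and a word of $N$ signs. There are $2^ND$ cells. A place $v$ belongs to $\kappa$ if $\sigma_v=\sigma$ and $z_v$ begins with the given word. For each cell, choose an arc $z$ beginning with its word, and use the coordinate $y=(x-z)/t^{N-1}$. For a fixed $\sigma$, the discs $\ord y\geq0$ of the different cells are disjoint, by Lemma~\ref{Lem: Arcs}(a).

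Let $o_\kappa\geq-4J$ be the least order of a coefficient of $F^\sigma$ as a polynomial in $y$. Let $\eta$ run over its roots in the disc, with multiplicity, and let $n_\kappa$ be their number. Then $\sum n_\kappa\leq DM$, and on the disc
\begin{equation}\label{Eq: Order on disc}
\ord F^\sigma=o_\kappa+\sum_\eta\ord(y-\eta).
\end{equation}
Lemma~\ref{Lem: Mahler} gives $\sum o_\kappa\leq0$. Hence at most $8JD2^N/T_3$ cells have $o_\kappa\geq T_3/2$.

Fix a cell, and let $Y\subset\QQ[\![t]\!]$ be the set of $y$-coordinates of the arcs $z_v$ for the places $v\in S_0$ belonging to it. Choose $y_1,y_2,\ldots\in Y$ successively, subject to
\begin{equation}\label{Eq: Greedy}
\sum_{i<j}\ord(y_j-y_i)<2T_1\qquad\text{for each }j,
\end{equation}
until no further choice is possible. Say we stop at $y_r$. Then $Q(y)=\prod_{i\leq r}(y-y_i)$ has order at least $2T_1$ on $Y$. Divide any element of $V(M)$, written in the coordinate $y$, by $Q$. By Lemma~\ref{Lem: Disc}, the quotient and the remainder have coefficients in $t^{-4J}\QQ[\![t]\!]$. So its values on $Y$ modulo $t^{T_1}$ depend only on the remainder modulo $t^{T_1}$. The cell therefore contributes at most $2T_1\min\{r,M\}$ to $\rho_0(M,S_0)$.

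The elements of $Y$ have at most two residues modulo $t$, by Lemma~\ref{Lem: Arcs}(a). So \eqref{Eq: Greedy} gives $r\leq4T_1$. The cells with $o_\kappa\geq T_3/2$ thus contribute at most
\[
\frac{8JD2^N}{T_3}\cdot2T_1\cdot4A\min\{M,J\}\leq\frac{128\,T_1^2DM}{T_3}\leq\frac{16\,T_1T_2DM}{T_3}.
\]

Now suppose that $o_\kappa<T_3/2$ and $r\geq1$. By \eqref{Eq: Greedy}, the set $I$ of indices $i$ with $\sum_{j\neq i}\ord(y_i-y_j)\leq8T_1$ has at least $r/2$ elements. Given a root $\eta$, let $i_0\in I$ maximize $\ord(y_i-\eta)$. Then $\ord(y_{i_0}-\eta)<T_2+1$, by the definition of $S_0$. For the other $i\in I$ we have $\ord(y_i-\eta)\leq\ord(y_i-y_{i_0})$. Hence
\[
\sum_{i\in I}\ord(y_i-\eta)\leq T_2+1+8T_1\leq2T_2 .
\]
By \eqref{Eq: Order on disc}, $\sum_\eta\ord(y_i-\eta)\geq T_3/2$ for each $i$. Comparing the two gives $r\leq8T_2n_\kappa/T_3$. So these cells also contribute at most $16\,T_1T_2DM/T_3$. The total is at most $32\,T_1T_2DM/T_3=JDM/4$.
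\end{proof}

Next we show that a single irreducible factor accounts for a heavy set of places.

\begin{lem}\label{Lem: Component}
There are a root $\alpha$ of $F$, a heavy set $S$, and for each $v\in S$ a branch $\sigma_v'$ of $L=k(\alpha)$ extending $\sigma_v$, such that
\[
\ord(\sigma_v'\alpha-z_v)\geq T_2 .
\]
Moreover $E=[L:\QQ(u)]$ is less than $4As$, and $\#\{\sigma_v':v\in S\}\geq E/(8A)$.
\end{lem}

\begin{proof}
Choose a root $\alpha_j$ of each irreducible factor of $F$ over $k$. Put $L_j=k(\alpha_j)$, $E_j=[L_j:\QQ(u)]$ and $H_j=H_{L_j}(\alpha_j)$. Then $\sum E_j\leq D(M-1)$. Also $\sum H_j\leq3JD$, by Lemma~\ref{Lem: Mahler} and \eqref{Eq: Growth}. For each $v\in\Sigma_\xi\smallsetminus S_0$, choose $j$ and a branch $\sigma_v'$ of $L_j$ extending $\sigma_v$ with $\ord(\sigma_v'\alpha_j-z_v)\geq T_2$. This partitions $\Sigma_\xi\smallsetminus S_0$ into sets $S_1,S_2,\ldots$.

For $F'\in V(M)$ and $v\in S_j$, Lemma~\ref{Lem: Disc} gives
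\begin{equation}\label{Eq: Congruence}
F'^{\,\sigma_v}(z_v)\equiv\sigma_v'\bigl(F'(\alpha_j)\bigr)\pmod{t^{T_1}}.
\end{equation}
So $\rho_0(M,S_j)$ is at most the dimension of the image of $V(M)$ in $L_j$. The elements of this image have finite poles bounded by $M$ times those of $\alpha_j$, and infinite poles bounded by \eqref{Eq: Growth}. They therefore lie in the Riemann--Roch space of an effective divisor of degree at most $3JE_j+MH_j$ over $\QQ$. The constant field of $L_j$ has degree at most $E_j$ over $\QQ$, so this space has dimension at most $4JE_j+MH_j$. Thus
\[
\sum_{j\geq1}\rho_0(M,S_j)\leq7JDM .
\]
By \eqref{Eq: Minimality}, at most $27$ disjoint heavy sets can be formed as unions of the $S_j$.

Suppose that no $S_j$ is heavy. Then we can group the $S_j$ into heavy sets of weight less than $2\varphi_0$, with a remainder of weight less than $\varphi_0$. Together with Lemma~\ref{Lem: Roots}, this gives $w(\Sigma_\xi)<56\varphi_0=\varphi/2$, a contradiction.

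So some $S=S_j$ is heavy, and we take $\alpha=\alpha_j$. The bound on $E$ follows from \eqref{Eq: Size of M}. By \eqref{Eq: Congruence}, $\rho_0(M,S)\leq2T_1\#\{\sigma_v':v\in S\}$. So by \eqref{Eq: Minimality}, the number of these branches exceeds $DM/(8A)\geq E/(8A)$.
\end{proof}

Applying $f$ doubles the canonical height of $\alpha$. On the other hand, each iterate of $\xi$ has an auxiliary polynomial of its own, and these keep the height bounded.

\begin{lem}\label{Lem: Preperiodic}
The element $\alpha$ of Lemma~\ref{Lem: Component} is preperiodic for $f$.
\end{lem}

\begin{proof}
We now put $\alpha_i=f^i(\alpha)$, $L_i=k(\alpha_i)$, $E_i=[L_i:\QQ(u)]$ and $H_i=H_{L_i}(\alpha_i)$. We prove by induction that $H_i\leq3JD$ for $0\leq i\leq n$. This is known for $i=0$. Let $1\leq i\leq n$, and assume it for $i-1$. Since $E_i\leq E_{i-1}$, we have $H_i\leq6JD$.

Let $B$ be the set of restrictions to $L_i$ of the branches $\sigma_v'$ with $v\in S$. Each branch of $L_i$ has $E/E_i$ extensions to $L$, so
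\[
E_i/(8A)\leq\#B\leq E_i .
\]
Put $M_i=4AE_i/D$, an integer at most $16A^2s\leq2^J$. By Lemma~\ref{Lem: Arcs}(b), $\ord(\sigma_v'\alpha_i-f^i(z_v))\geq T_2-i$. As $T_2-n-5J\geq T_2/2$, Lemma~\ref{Lem: Disc} gives
\begin{equation}\label{Eq: Congruence i}
\ord\Bigl(F'^{\,\sigma_v}(f^i(z_v))-\sigma_v'\bigl(F'(\alpha_i)\bigr)\Bigr)\geq T_2/2\qquad(F'\in V(M_i),\ v\in S).
\end{equation}
In particular $\rho_i(M_i,S)\leq2T_1\#B\leq JDM_i/2$. Let $F_i\in V(M_i)$ be the nonzero polynomial given by Corollary~\ref{Cor: Auxiliary}. By \eqref{Eq: Congruence i}, the element $\gamma=F_i(\alpha_i)$ has order at least $T_2/2$ on each branch in $B$. Using \eqref{Eq: Growth} on the other branches, we find
\[
p_{L_i}(\gamma)+\sum_\sigma\|\sigma\gamma\|\leq M_iH_i+3JE_i-\frac{T_2E_i}{16A}\leq(24A+3-25A)JE_i<0 .
\]
By \eqref{Eq: Product formula}, $\gamma=0$. So $\alpha_i$ is a root of $F_i$, and $H_i\leq3JD$ by Lemma~\ref{Lem: Mahler} and \eqref{Eq: Growth}. This completes the induction.

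Since $E_n\geq D$ and $2E\leq2^J$, we conclude that
\[
\hh_f(\alpha)=2^{-n}H_n/E_n\leq3J\,2^{-n}<2^{-C_1J}\leq(2E)^{-C_1}.
\]
The degree of $\alpha$ over $\QQ(u)$ is at most $E$, so Proposition~\ref{Prop: Lehmer} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Lifting}]
Let $W'$ be the union of $W$ and the orbit of $\alpha$. Then $\QQ[u][W']=R[\alpha]$ and $\QQ(u,W')=L$. By Corollary~\ref{Cor: Count}, $f^p(\alpha)=f^q(\alpha)$ for some $0\leq p<q\leq8J$. So for $v\in S$,
\[
\ord\bigl(f^q(z_v)-f^p(z_v)\bigr)\geq T_2-8J\geq T_1.
\]
Proposition~\ref{Prop: Transfer}, applied to the form $Z_q-Z_p$, gives $\xi_p=\xi_q$.

Let $v\in S$. As $q\leq N_0$, we now have $|\xi_i|_v\leq2|\theta|_v$ for all $i$. By Lemma~\ref{Lem: Itinerary}, $\xi=\operatorname{ev}_v(z_\eps)$, where $\eps$ is the full sign sequence of $\xi$ at $v$. The preperiodic point $\sigma_v'\alpha$ is an arc as well. The sign sequences of $z_\eps$ and $\sigma_v'\alpha$ both have period $q-p$ from index $p$ on, and both share their first $q$ terms with that of $z_v$. They are therefore equal.

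So $\operatorname{ev}_v\circ\,\sigma_v'$ is a homomorphism $R[\alpha]\to K_v$ that extends $\pi$ and sends $\alpha$ to $\xi$. It takes values in $K$ and does not depend on $v\in S$; call it $\pi'$. For $v\in\Sigma\smallsetminus S$, choose $\sigma_v'$ by Lemma~\ref{Lem: Branch}. The conditions \eqref{Eq: Lift} hold by Lemma~\ref{Lem: Component}.
\end{proof}

\section{Preperiodic Points, Heights and Pre-images}\label{Sec: Proofs}

\begin{proof}[Proof of Theorem~\ref{Thm: General}]
Replace $K$ by $K(\theta)$ with $\theta^2=-c$, and $\Sigma$ by the set of places above it. We apply \S\S\ref{Sec: Forms}--\ref{Sec: Lifting} with $2s$ in place of $s$. We have $|\theta|_v=|c|_v^{1/2}$ and $h(\theta)=h(c)/2$, and $T_3$ and $N_0$ are $O_\varphi(\log s)$. So if $C(\varphi)$ is large enough, then \eqref{Eq: Standing} holds, and every $\xi$ with $\hh_c(\xi)\leq h(c)/s^{C(\varphi)}$ is small.

Take any finite set of small points. Starting from the lift with $W$ empty, apply Theorem~\ref{Thm: Lifting} to each of them in turn. We obtain a lift for which $\pi(W)$ contains them all. The field $\QQ(u,W)$ has degree at most $8As$ over $\QQ(u)$. Since $\pi\circ f=f_c\circ\pi$, the theorem follows from Corollary~\ref{Cor: Count}.
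\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Main}]
Take $C=2C(1/2)$, and let $\Sigma$ be the set of places with $|c|_v\geq s^{C(1/2)}$. The other bad places contribute at most $C(1/2)\,s\log s\leq h(c)/2$ to the height. So Theorem~\ref{Thm: General} applies with $\varphi=1/2$. Here $A=8064$ and $16A<2^{17}$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{Cor: Preimages} and~\ref{Cor: Others}]
The pre-images of a preperiodic point are preperiodic, so they are counted by Theorem~\ref{Thm: Main}(a). If $a$ is not preperiodic and $f_c^N(\xi)=a$, then
\[
2^Nh(c)/s^C\leq2^N\hh_c(\xi)=\hh_c(a)\leq h(a)+h(c)+\log2\leq h(a)+2h(c).
\]
This proves Corollary~\ref{Cor: Preimages}.

For Corollary~\ref{Cor: Others}(a), it suffices to take for $s$ the larger of $2$ and the number of bad places. Then $h(c)=m\,h(b)\geq m\log s!\geq\frac12ms\log s$, so \eqref{Eq: Hypothesis} holds when $m\geq2C$. For (b), apply Theorem~\ref{Thm: General} to $K=\QQ(\xi)$, with $\varphi=1$, $s=d$, and $\Sigma$ the set of archimedean places. Any $C'\geq2C(1)$ will do.
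\end{proof}

\begin{remark}\label{Rem: Sharp}
Let $s=2^q$, and let $c<-2$ be an integer satisfying \eqref{Eq: Hypothesis}. In a field of degree at most $s$ it has at most $s$ bad places. A point of exact period $q=\log_2s$ generates such a field. So does a $q\tth$ pre-image of $0$, whose canonical height is positive and at most $h(c)/s$. Thus the bound on periods in Theorem~\ref{Thm: Main} is sharp up to the additive constant, the count of preperiodic points is sharp up to a constant factor, and the height bound is sharp up to the value of the exponent.
\end{remark}

\end{document}
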